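\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\theoremstyle{definition}
\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\title{One symmetry implies integrability for regular scalar evolution equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a scalar evolution equation which is analytic and non-degenerate near a constant state, and which has one higher symmetry, has infinitely many. We also prove that it commutes with an integrable equation of order two, three or five. This establishes Fokas's conjecture for all such equations, with no assumption of homogeneity or polynomiality.
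\end{abstract}

\section{Introduction}
The Korteweg--de Vries (KdV) equation
\[
u_t=u_3+3uu_1,\qquad u_j=\p_x^ju,
\]
commutes with a flow of every odd order. The existence of infinitely many such flows is the notion of integrability on which the symmetry approach to classification is built \cite{IS,F80,MSS}. Consider a general scalar evolution equation
\begin{equation}\label{eq}
u_t=K(u,u_1,\dots,u_n),\qquad n\ge2 .
\end{equation}
For functions $K,S$ of finitely many variables $u=u_0,u_1,\dots$, put
\[
D=\sum_{j\ge0}u_{j+1}\frac{\p}{\p u_j},\qquad K_*=\sum_{j\ge0}\frac{\p K}{\p u_j}D^j,\qquad [K,S]=S_*K-K_*S .
\]
The order of $S$ is the largest $j$ such that $S$ depends on $u_j$. The function $S$ is a \emph{symmetry} of \eqref{eq} if $[K,S]=0$. It is a \emph{higher symmetry} if it is not the sum of a constant multiple of $K$ and a symmetry of order at most one.

Two conjectures on the equations \eqref{eq} have accompanied the classification programme. The first is due to Fokas \cite{F80,F87}, and says that an equation with one higher symmetry has infinitely many. The second says that every integrable hierarchy contains an equation of order $2$, $3$ or $5$, so that classification at higher orders produces nothing new, see \cite{MS}.

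The strongest results known to us are those of Sanders and Wang. They proved both conjectures for polynomial equations $u_t=u_n+f(u,\dots,u_{n-1})$ that are homogeneous under a scaling in which $u$ has positive weight \cite{SW98}, and for homogeneous equations in which $u$ has weight zero \cite{SW00}. Without homogeneity there are necessary conditions for integrability \cite{MSS,MN} and restrictions on the dependence on the highest derivatives \cite{Bi}. To our knowledge both conjectures have remained open even for polynomial equations with leading term $u_n$. The analogue of the first one is false for systems \cite{BSW,KS}, and a counterpart of it for quantum spin chains is proved in \cite{Ho}.

In this paper we remove the assumptions of homogeneity and polynomiality. We fix a constant state $u=c_0$, $u_1=u_2=\dots=0$, and denote by $\A$ the ring of germs at this point of holomorphic functions of finitely many $u_j$. We call \eqref{eq} \emph{regular} if $K\in\A$ and the separant $\p K/\p u_n$ does not vanish at this point. The constant state need not be a solution. Thus every polynomial or entire equation is regular at a suitable $c_0$, unless its separant vanishes on all constants.

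Our starting point is the method by which Liu, Wang and Zhang \cite[Lemma 3.1 and Corollary 3.1]{LWZ} obtain tau-symmetric densities for the logarithmic flows of the extended Ablowitz--Ladik hierarchy. They show that differential polynomials $g_q$ satisfying $\p g_q/\p t^r=\p g_r/\p t^q$ have a common \emph{local} potential when the leading parts of the commuting flows are sufficiently independent. They apply this order by order, and then identify objects by their leading terms. We do the same with the two flows $K$ and $S$, replacing the expansion in the dispersion parameter by the expansion in the amplitude around the constant state. Locality of the potential then fails only in degrees two and three, and the main work is to determine how it can fail there.

Several other ingredients come from earlier work. We use the symbolic calculus of Gelfand and Dickey \cite{GD}, multi-exponential solutions as in \cite{Ro}, and the resonance manifolds of Zakharov and Schulman \cite{ZS}. The reduction to degrees two and three is, in the homogeneous case, the implicit function theorem of \cite{SW98}. As in that paper we rely on a theorem of Beukers \cite{Be}, stated below as Theorem \ref{beu}. The new steps are the determination of the resonances for an arbitrary dispersion law, the treatment of flows that move the constant state, and the proof of convergence.

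Consider the three nested sets
\[
\Sigma_1=\{2,3,4,\dots\},\qquad \Sigma_2=\{3,5,7,\dots\},\qquad \Sigma_3=\{l\ge5\mid l\equiv\pm1 \bmod 6\}.
\]
Our result is as follows.

\begin{main}
Let the equation \eqref{eq} be regular, and suppose that it has a higher symmetry in $\A$. Then for one of the sets $\Sigma\in\{\Sigma_1,\Sigma_2,\Sigma_3\}$ it has pairwise commuting symmetries $T^{(l)}\in\A$, $l\in\Sigma$, where $T^{(l)}$ has order $l$. Every symmetry in $\A$, including $K$ itself, is the sum of a linear combination of the $T^{(l)}$ and a symmetry of order at most one.
\end{main}

Both conjectures therefore hold for regular equations. Moreover, a regular equation is integrable if and only if it has a higher symmetry of order at most seven. For polynomial equations with constant separant we also obtain infinitely many polynomial symmetries (Corollary \ref{poly}). We do not prove the conjectures for equations that are singular or degenerate at every constant state, or that depend explicitly on $x$.

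In Sect.\,2 we attach a sequence of rational functions $Y_k$ to a pair of commuting flows. In Sect.\,3 we prove the locality statement, which restricts the poles of $Y_k$ for $k\ge3$. In Sect.\,4 we classify the poles of $Y_2$. In Sect.\,5 we construct the symmetries and prove the Main Theorem. Sect.\,6 contains concluding remarks.

\section{The multi-exponential solutions of two commuting flows}
In this section we normalize the pair $K,S$ and rewrite the symmetry condition as a sequence of identities between rational functions. We translate $u$ so that the constant state is the origin.

Let $\p_K=\sum_j(D^jK)\,\p/\p u_j$, acting on differential operators through their coefficients. Linearization of the bracket gives
\begin{equation}\label{lin}
[K,S]_*=\p_K(S_*)-\p_S(K_*)-[K_*,S_*].
\end{equation}
The next fact is standard.

\begin{lem}\label{sep}
If \eqref{eq} is regular and $S\in\A$ is a symmetry of order $m\ge2$, then $\p S/\p u_m$ is a nonzero constant multiple of $(\p K/\p u_n)^{m/n}$.
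\end{lem}
\begin{proof}
Put $a=\p K/\p u_n$ and $b=\p S/\p u_m$. The coefficient of $D^{n+m-1}$ in \eqref{lin} gives $n\,aDb=m\,bDa$, that is, $D(ba^{-m/n})=0$.
\end{proof}

Let $S$ be a higher symmetry. By the lemma we can subtract a multiple of $K$ and assume that its order $m\ge2$ is different from $n$. Denote by $\kappa(u)$ and $s(u)$ the restrictions of $K$ and $S$ to constants. They satisfy $\kappa s'=s\kappa'$. We can therefore replace $K,S$ by another basis of their span, with the same two orders, so that one of the following holds:
\begin{itemize}
\item[(A)] $\kappa(0)=s(0)=0$;
\item[(B)] $\kappa\equiv0$ and $s(0)\ne0$.
\end{itemize}
Indeed, if (A) fails then $\kappa$ and $s$ are proportional. If one of them vanishes identically, we call the corresponding function $K$. Otherwise we subtract from the function of higher order a suitable multiple of the other one, and call the result $K$. Until the proof of the Main Theorem, $K,S$ denote this normalized pair, and $n\ne m$ their orders. Both separants are nonzero at the origin.

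The symbols of a formal series $H$ in the variables $u_j$ are
\[
H_k(\xi_1,\dots,\xi_k)=\sum_{j_1,\dots,j_k}\frac{\p^kH}{\p u_{j_1}\cdots\p u_{j_k}}(0)\,\xi_1^{j_1}\cdots\xi_k^{j_k},\qquad k\ge1 .
\]
We only consider series whose homogeneous components are polynomials. Those without constant term correspond bijectively to sequences of symmetric polynomials $H_k$. The series has order at most $l$ if and only if every $H_k$ has degree at most $l$ in $\xi_1$. We write $\omega=K_1$ and $\nu=S_1$, so that $\deg\omega=n$ and $\deg\nu=m$.

For a polynomial $\Omega(\xi)$ and $k\ge2$ put
\[
G_\Omega(\xi_1,\dots,\xi_k)=\Omega(\xi_1)+\dots+\Omega(\xi_k)-\Omega(\xi_1+\dots+\xi_k).
\]
The number of variables will be clear from the context. We write $P_l$ for $G_{\xi^l}$. Up to a constant, $P_n$ is the leading form of $G_\omega$, that is, its homogeneous part of highest degree.

Define symmetric rational functions $Y_k(\xi_1,\dots,\xi_k)$ by $Y_1=1$ and
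\begin{equation}\label{YK}
G_\omega Y_k=R_k[K],\qquad R_k[H]=\sum H_j(\xi_{I_1},\dots,\xi_{I_j})\,Y_{I_1}\cdots Y_{I_j},\qquad k\ge2 .
\end{equation}
The sum is over the partitions of $\{1,\dots,k\}$ into $j\ge2$ blocks $I_1,\dots,I_j$. Here $\xi_I=\sum_{i\in I}\xi_i$, and $Y_I$ is $Y_{|I|}$ evaluated at $(\xi_i)_{i\in I}$. In particular $R_2[H]=H_2$, and
\begin{equation}\label{R3}
\begin{split}
R_3[H]=H_3&+H_2(\xi_1+\xi_2,\xi_3)Y_2(\xi_1,\xi_2)+H_2(\xi_1+\xi_3,\xi_2)Y_2(\xi_1,\xi_3)\\
&+H_2(\xi_2+\xi_3,\xi_1)Y_2(\xi_2,\xi_3).
\end{split}
\end{equation}

\begin{lem}\label{crit}
Let $T$ be a formal series without constant term, with $T_1=\Omega$, and let $k\ge2$. If $R_j[T]=G_\Omega Y_j$ for $2\le j<k$, then $[K,T]_j=0$ for $j<k$, and
\begin{equation}\label{br}
[K,T]_k=G_\omega\bigl(R_k[T]-G_\Omega Y_k\bigr).
\end{equation}
Hence $[K,T]=0$ if and only if $R_k[T]=G_\Omega Y_k$ for all $k\ge2$. A symmetry of $K$ without constant and linear terms is zero.
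\end{lem}
\begin{proof}
Let $\epsilon_1,\dots,\epsilon_k$ be commuting variables with $\epsilon_i^2=0$, and put
\[
E_I=\prod_{i\in I}\epsilon_i\,e^{\xi_ix+\omega(\xi_i)t},\qquad U=\sum_{I\ne\emptyset}Y_IE_I .
\]
By Taylor's formula the coefficient of $E_{\{1,\dots,k\}}$ in $H(U)$ is $H_1(\xi_1+\dots+\xi_k)Y_k+R_k[H]$. So \eqref{YK} says that $U_t=K(U)$.

Let $\mathcal L=\p_t-K_*|_{u=U}$. Then $\mathcal L\,T(U)=[K,T](U)$. Also $\mathcal L$ annihilates $V_\Omega=\sum_i\Omega(\xi_i)\,\epsilon_i\,\p U/\p\epsilon_i$, since $\epsilon_i\p/\p\epsilon_i$ is a derivation. The difference $T(U)-V_\Omega$ contains no $E_I$ with $|I|=1$, and for $|I|=j\ge2$ the coefficient of $E_I$ is $R_j[T]-G_\Omega Y_j$ evaluated at $(\xi_i)_{i\in I}$. Finally, $\mathcal LE_I$ equals $G_\omega\bigl((\xi_i)_{i\in I}\bigr)E_I$ plus terms with larger index sets.

Comparing coefficients in $\mathcal L(T(U)-V_\Omega)=[K,T](U)$, in increasing order of $|I|$, gives the first assertion. The others follow because $G_\omega\ne0$ and $R_k[T]$ is the sum of $T_k$ and terms that are linear in $T_2,\dots,T_{k-1}$.
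\end{proof}

In case (B) the flow $S$ moves the constant state, so we expand at all constants $c$ near $0$. Put
\[
K^c=K(c+u,u_1,\dots),\qquad S^c=S(c+u,u_1,\dots)-s(c).
\]
Neither has a constant term, and $[K,S]=0$ becomes
\begin{equation}\label{param}
[K^c,S^c]=s(c)\,\p_cK^c .
\end{equation}
The left-hand side has no linear part, so $\omega$ does not depend on $c$. Since $K_2(0,\xi)=\p_c\omega(\xi)$, we obtain
\begin{equation}\label{K20}
K_2(0,\xi)=0\qquad\text{in case (B)}.
\end{equation}
The symbols of $S^c$, including $\nu$, may depend on $c$. Each $Y_k$ is now a polynomial with coefficients holomorphic in $c$, divided by a polynomial that does not depend on $c$.

\begin{lem}\label{YSl}
For $k\ge2$ we have
\begin{equation}\label{YS}
s\,\p_cY_k+G_\nu Y_k=R_k[S],
\end{equation}
where the first term is absent in case (A).
\end{lem}
\begin{proof}
In case (A) this is Lemma \ref{crit}. In case (B), differentiating $U_t=K^c(U)$ gives $\mathcal L\,\p_cU=(\p_cK^c)(U)$. By \eqref{param}, the operator $\mathcal L$ then annihilates $S^c(U)-V_\nu-s\,\p_cU$. This expression contains no $E_I$ with $|I|=1$. It therefore vanishes, by the comparison of coefficients used above.
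\end{proof}

\section{Locality of the common potential}
The equations \eqref{YK} and \eqref{YS} say that $Y_k$ is a common potential of $R_k[K]$ and $R_k[S]$ with respect to two commuting linear operators. Polynomial symbols correspond to local expressions, so the poles of $Y_k$ measure its nonlocality. In this section we prove the counterpart of \cite[Lemma 3.1]{LWZ}: apart from two exceptions in low degree, solving these equations creates no poles.

The independence of the two flows enters through the following lemma.

\begin{lem}\label{indep}
Let $\omega,\nu$ be any polynomials of distinct degrees $n,m\ge2$.
\begin{enumerate}
\item[(i)] Suppose that $k\ge4$, or that $k=3$ and $\omega$ is not odd, or that $k=2$ and $\omega(0)\ne0$. Then $G_\omega$ is irreducible, and $G_\nu$ is not constant on its zero set.
\item[(ii)] Suppose that $k=3$ and $\omega$ is odd. Then the three forms $\xi_i+\xi_j$, $i<j$, are simple factors of $G_\omega$. Every other irreducible factor involves all three variables, and $G_\nu$ is not constant on its zero set.
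\end{enumerate}
\end{lem}
\begin{proof}
Put $\delta=\xi_1+\dots+\xi_{k-1}$ and write
\[
G_\omega=\sum_{i<k}\omega(\xi_i)-\bigl(\omega(\xi_k+\delta)-\omega(\xi_k)\bigr).
\]
The bracket is divisible by $\delta$. It has degree $n-1$ in $\xi_k$, and its leading coefficient is a nonzero constant times $\delta$.

(i) In each of the listed cases the first sum is not divisible by $\delta$. For $k\ge4$, divisibility would give $\omega'(\xi_1)=\omega'(\xi_2)$ identically. Thus $G_\omega$ is irreducible by Eisenstein's criterion, applied to the reversed polynomial in $\xi_k$. Moreover, on $G_\omega=0$ the $\delta$-adic valuation of $\xi_k$ is $-1/(n-1)$.

If $m>n$, the term $\delta\xi_k^{m-1}$ of $G_\nu$ has negative valuation, and all other terms have larger valuation. So $G_\nu$ is not constant on $G_\omega=0$. If $m<n$, then $G_\nu$ minus a constant is nonzero and has smaller degree in $\xi_k$ than $G_\omega$, which gives the same conclusion.

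(ii) Now
\begin{equation}\label{plane}
G_\omega=\delta\bigl(\omega'(\xi_1)-\omega'(\xi_3)\bigr)+O(\delta^2),\qquad\delta=\xi_1+\xi_2,
\end{equation}
so $\delta$ is a simple factor. A factor free of $\xi_3$ must divide the leading coefficient, hence equals $\delta$ up to a constant. By symmetry it only remains to prove the last assertion.

Suppose that it fails for some factor, and let $h$ be an irreducible factor of its leading form. Then $h$ divides both $P_m$ and $P_n/\prod_{i<j}(\xi_i+\xi_j)$. If $m$ is even, this contradicts (i) applied to the pair $\xi^m,\xi^n$. Let $m$ be odd, and substitute $\xi_1=d+y$, $\xi_2=d-y$, $\xi_3=z-d$. For odd $l$ we get
\[
P_l=2d\bigl(\Phi_l(y,d)-\Phi_l(z,d)\bigr),\qquad \Phi_l(y,d)=l\,y^{l-1}+\tbinom l3y^{l-3}d^2+\cdots .
\]
The restriction of $h$ to $d=0$ divides $(y^{n-1}-z^{n-1})/(y^2-z^2)$. So it has a simple zero $(y,z)=(1,\varepsilon)$ with $\varepsilon^2\ne1$, and $h=0$ has a power series solution $y=1$, $z=z(d)$ with $z(0)=\varepsilon$. This series solves $\Phi_l(z,d)=\Phi_l(1,d)$ for both $l=n$ and $l=m$. That equation forces $\varepsilon^{l-1}=1$ and
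\[
z=\varepsilon\Bigl(1+\frac{l-2}{6}(1-\varepsilon^{-2})d^2+\cdots\Bigr),
\]
which contradicts $n\ne m$.
\end{proof}

We say that a rational function is \emph{regular along} an irreducible hypersurface if it has no pole at a generic point of it. In case (B) we require this for all $c$ near $0$.

\begin{lem}\label{pole}
Let $C\subset\C^k$ be an irreducible hypersurface along which all $Y_I$ with $I\subsetneq\{1,\dots,k\}$ are regular. If $Y_k$ is not regular along $C$, then $G_\omega=0$ on $C$ and $G_\nu$ is constant on $C$. In case (B), $\nu$ is taken here at $c=0$.
\end{lem}
\begin{proof}
Both $R_k[K]$ and $R_k[S]$ are regular along $C$. Let $\varphi=0$ be the reduced equation of $C$. Let $e\ge1$ be the largest order of the pole of $Y_k$ along $C$, and put $\rho=(\varphi^eY_k)|_C$. By \eqref{YK} and \eqref{YS},
\[
G_\omega\rho=0,\qquad s\,\p_c\rho+G_\nu\rho=0\qquad\text{on }C.
\]
This proves the assertion in case (A). In case (B) it gives
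\[
\rho(c)=\rho(0)\exp\Bigl(-\int_0^c\frac{G_\nu}{s}\,dc\Bigr).
\]
So $\rho(0)\ne0$, and the exponential is a rational function on $C$. The exponent is a polynomial function on $C$. If it were not constant, its exponential would have an essential singularity at infinity on some algebraic curve in $C$. Hence it is constant on $C$ for each $c$, and we differentiate at $c=0$.
\end{proof}

\begin{cor}\label{loc}
Let $k\ge3$, and let $C$ be a component of $G_\omega=0$ in $\C^k$. If $k=3$ and $\omega$ is odd, assume that $C$ is not one of the planes $\xi_i+\xi_j=0$. Then $Y_I$ is regular along $C$ for every $I\subseteq\{1,\dots,k\}$.

If $m$ is even, then $Y_2$ and $Y_3$ are regular along $\xi_1+\xi_2=0$.
\end{cor}
\begin{proof}
By Lemma \ref{indep} the equation of $C$ involves all $k$ variables, so $Y_I$ is regular along $C$ for proper subsets $I$. Lemmas \ref{indep} and \ref{pole} then give the regularity of $Y_k$.

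For $k=2,3$ the restriction of $G_\nu$ to $\xi_1+\xi_2=0$ equals $\nu(\xi_1)+\nu(-\xi_1)$ up to an additive constant. It is not constant if $m$ is even. We apply Lemma \ref{pole} first to $Y_2$ and then to $Y_3$.
\end{proof}

From now on we set $c=0$ in case (B). The next lemma controls the exceptional planes.

\begin{lem}\label{alt}
Let $\omega$ be odd. Then either $Y_2$ is regular along $\xi_1+\xi_2=0$, or $K_2(0,\xi)=0$. Consequently $R_3[K]$ is regular along the planes $\xi_i+\xi_j=0$, and $Y_3$ has at most simple poles along them.
\end{lem}
\begin{proof}
Suppose that $Y_2$ has a pole along $\delta=\xi_1+\xi_2=0$. It is simple, because $\delta$ is a simple factor of $G_\omega(\xi_1,\xi_2)$. In case (B) the first assertion is \eqref{K20}.

In case (A), the identity $G_\nu Y_2=S_2$ shows that $G_\nu(\xi,-\xi)=0$, so $\nu$ is odd. We restrict the identity $G_\nu R_3[K]=G_\omega R_3[S]$ to $\delta=0$, using \eqref{R3} and \eqref{plane}. After cancelling the residue of $Y_2$ we obtain
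\[
\bigl(\nu'(\xi_1)-\nu'(\xi_3)\bigr)K_2(0,\xi_3)=\bigl(\omega'(\xi_1)-\omega'(\xi_3)\bigr)S_2(0,\xi_3).
\]
The two brackets have different degrees in $\xi_1$, so $K_2(0,\xi_3)=0$.

The second assertion follows from \eqref{R3} and \eqref{plane}.
\end{proof}

\section{The resonances of three waves}
In this section we determine the possible denominators of $Y_2$. Put $\zeta=e^{\pi i/3}$, so that $1+\zeta^2=\zeta$. We use the following result.

\begin{theorem}[Beukers \cite{Be}]\label{beu}
For distinct integers $n,m\ge2$, every common zero of the polynomials $(1+t)^n-1-t^n$ and $(1+t)^m-1-t^m$ belongs to $\{0,-1,\zeta^2,\zeta^{-2}\}$.
\end{theorem}

Let $f(\xi_1,\xi_2)$ be the denominator of $Y_2$ in lowest terms. Define
\[
Q=\begin{cases}\operatorname{lcm}(f,\ \xi_1+\xi_2)&\text{if $\omega$ is odd and $m$ is odd},\\ f&\text{otherwise.}\end{cases}
\]
Then $Q$ divides $G_\omega(\xi_1,\xi_2)$, and it is symmetric up to sign. By \eqref{YK}, \eqref{R3}, Corollary \ref{loc} and Lemma \ref{alt},
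\begin{equation}\label{den3}
Q(\xi_1,\xi_2)\,Q(\xi_1,\xi_3)\,Q(\xi_2,\xi_3)\,Y_3\quad\text{is a polynomial.}
\end{equation}

\begin{pro}\label{list}
Up to a constant factor, $Q=(\xi_1\xi_2)^eQ_1$ with $e\in\{0,1\}$, and one of the following holds for some $p,q\in\C$:
\begin{enumerate}
\item[(1)] $Q_1=1$;
\item[(2)] $Q_1=\xi_1+\xi_2-p$;
\item[(3)] $Q_1=(\xi_1+\xi_2)(\xi_1^2+\xi_1\xi_2+\xi_2^2-q)$.
\end{enumerate}
In case $(j)$ both $n$ and $m$ belong to $\Sigma_j$.
\end{pro}
\begin{proof}
If $\omega(0)\ne0$, then $Q=1$ by Lemmas \ref{indep} and \ref{pole}. Let $\omega(0)=0$. Then $\xi_1\xi_2$ divides $G_\omega$, and the leading form of the quotient is prime to $\xi_1\xi_2$. So $Q=(\xi_1\xi_2)^eQ_1$ with $e\le1$, and the leading form of $Q_1$ is a constant times a product of factors $\xi_2-t\xi_1$ with $t\neq0$. We call these numbers $t$ the \emph{slopes}. They are permuted, with multiplicities, by $t\mapsto1/t$.

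By Lemma \ref{pole} and the definition of $Q$, each slope is a zero of both $P_n(1,t)$ and $P_m(1,t)$. By Theorem \ref{beu} it is $-1$ or $\zeta^{\pm2}$. The slope $-1$ forces $n,m$ to be odd, and it has multiplicity at most one because it is a simple zero of $P_n(1,t)$. The slopes $\zeta^{\pm2}$ force $n,m\equiv\pm1\bmod6$. If they do not occur, we are in case (1) or (2). Suppose from now on that they occur. We must show that (3) holds.

\emph{Step 1: a divisibility relation.} The roots $\eta$ of $Q_1(\xi,\eta)=0$ are Puiseux series at $\xi=\infty$, with leading terms $t\xi$ given by the slopes. Choose a root $\alpha(\xi)=\zeta^2\xi+\cdots$, and put
\[
\gamma(\xi)=\xi+\alpha(\xi)=\zeta\xi+\cdots .
\]
The root $\alpha$ is a branch of an irreducible component $C=\{\varphi=0\}$ of $f=0$. Let $r$ be the multiplicity of $\varphi$ in $f$, which is also its multiplicity in $Q$.

On $C\times\C$ we have $G_\omega(\xi_1,\xi_2,\eta)=G_\omega(\xi_1+\xi_2,\eta)$. This is not identically zero, since $\xi_1+\xi_2$ is not constant on $C$. Only one term of \eqref{R3} has a pole along $C\times\C$. Hence \eqref{YK} gives
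\[
(\varphi^rY_3)\big|_{C\times\C}=(\varphi^rY_2)\big|_C\cdot\frac{K_2(\xi_1+\xi_2,\eta)}{G_\omega(\xi_1+\xi_2,\eta)}
=(\varphi^rY_2)\big|_C\cdot Y_2(\xi_1+\xi_2,\eta),
\]
where the first factor is nonzero and independent of $\eta$. Comparing the denominators in $\eta$ by means of \eqref{den3}, we find that
\begin{equation}\label{clos}
f(\gamma(\xi),\eta)\quad\text{divides}\quad Q(\xi,\eta)\,Q(\alpha(\xi),\eta)
\end{equation}
as polynomials in $\eta$ over the field of Puiseux series.

\emph{Step 2: the roots.} Let $\mu\ge1$ be the multiplicity of the slope $\zeta^2$. Then $f(\gamma,\eta)$ has $\mu$ roots with leading term $\zeta^2\cdot\zeta\xi=-\xi$. The factor $Q(\alpha,\eta)$ has no such root, since $\zeta$ is not a slope, and $Q(\xi,\eta)$ has at most one. So $\mu=1$, and the slope $-1$ occurs.

Thus $Q_1(\xi,\eta)$ has exactly three roots
\[
\alpha=\zeta^2\xi+\cdots,\qquad \beta=\zeta^{-2}\xi+\cdots,\qquad \sigma=-\xi+\cdots .
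\]
Their slopes are distinct, so they are Laurent series in $\xi^{-1}$. Together with $\gamma$ they lie in the group of series $t\xi+O(1)$, $t\neq0$, under composition. We write this group multiplicatively. The symmetry of $Q$ gives $\beta=\alpha^{-1}$ and $\sigma^2=1$.

The series $\alpha\gamma$ and $\beta\gamma$ are roots of $f(\gamma,\eta)$, with leading terms $-\xi$ and $-\zeta^2\xi$. The only roots of the product in \eqref{clos} with these leading terms are $\sigma$ and $\sigma\alpha$. Therefore
\[
\alpha\gamma=\sigma,\qquad \alpha^{-1}\gamma=\sigma\alpha .
\]

\emph{Step 3: solution of the relations.} Eliminating $\gamma$ gives $\sigma\alpha\sigma=\alpha^{-2}$. Conjugating by $\sigma$ once more gives $\alpha=\alpha^4$. So $\alpha^3=1$, and $\sigma$ commutes with $\alpha$. It follows that
\[
\gamma^2=\alpha,\qquad\gamma^3=\sigma,\qquad\gamma^4=\beta .
\]
The definition of $\gamma$ now reads $\xi-\gamma(\xi)+\gamma^2(\xi)=0$. Substitute $\gamma(\xi)$ for $\xi$ and add the result to the original identity. We get $\xi+\gamma^3(\xi)=0$, that is, $\sigma(\xi)=-\xi$. Then $\beta(\xi)=-\gamma(\xi)$, and so $\alpha(\xi)+\beta(\xi)=-\xi$.

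Consequently $Q_1(\xi,\eta)=(\eta+\xi)\bigl(\eta^2+\xi\eta+g(\xi)\bigr)$ for a polynomial $g$, up to a constant factor. Symmetry forces $g=\xi^2-q$.
\end{proof}

\begin{rem}
Relation \eqref{clos} resembles the cancellation of poles between different channels in the tree amplitudes of affine Toda theories \cite{DP}. It also excludes a double pole of $Y_2$ along the conic. The corresponding possibility of a homogeneous hierarchy starting at order seven was ruled out in \cite{SW98} by computer algebra.
\end{rem}

\begin{rem}
All three cases occur, and the constants $p,q$ need not vanish. The Burgers equation gives case (1), and the KdV equation gives case (2) with $p=0$. For the Ibragimov--Shabat equation $u_t=u_3+3u^2u_2+9uu_1^2+3u^4u_1$ at $u=c_0\ne0$ we find
\[
Y_2=-2c_0\Bigl(\frac{\xi_1+\xi_2}{\xi_1\xi_2}+\frac1{\xi_1+\xi_2+2c_0^2}\Bigr),
\]
which is case (2) with $p=-2c_0^2$. For the Sawada--Kotera equation $u_t=u_5+5uu_3+5u_1u_2+5u^2u_1$ at $u=c_0$ we find
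\[
Y_2=-\frac{\xi_1^2+\xi_2^2+2c_0}{\xi_1\xi_2(\xi_1^2+\xi_1\xi_2+\xi_2^2+3c_0)},
\]
which is case (3) with $q=-3c_0$.
\end{rem}

\section{The hierarchy of symmetries}
In this section we construct the symmetries as formal series, prove that they converge, and deduce the Main Theorem. Let $\Sigma=\Sigma_j$ in case $(j)$ of Proposition \ref{list}.

\begin{lem}\label{disp}
For every $l\in\Sigma$ there is a polynomial $\Omega$ of degree $l$ such that $\Omega(0)=0$ and $Q$ divides $G_\Omega(\xi_1,\xi_2)$.
\end{lem}
\begin{proof}
The polynomial $Q$ is squarefree, and $\Omega(0)=0$ implies that $\xi_1\xi_2$ divides $G_\Omega$. So it suffices that $G_\Omega$ vanish on $Q_1=0$. In case (1) take $\Omega=\xi^l$. In case (2) take $\Omega=(\xi-p/2)^l+(p/2)^l$.

In case (3) put $w=\xi^3-q\xi$ and take
\[
\Omega=\xi\,w^{2i}\quad(l=6i+1),\qquad \Omega=\bigl(\xi^2-\tfrac23q\bigr)w^{2i+1}\quad(l=6i+5).
\]
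These polynomials are odd, so $G_\Omega$ vanishes on the line $\xi_1+\xi_2=0$, and $G_\Omega=\Omega(\xi_1)+\Omega(\xi_2)+\Omega(\xi_3)$ with $\xi_3=-\xi_1-\xi_2$. On the conic, $w$ takes the same value at $\xi_1,\xi_2,\xi_3$, while $\sum\xi_i=0$ and $\sum\xi_i^2=2q$. Hence $G_\Omega$ vanishes there too.
\end{proof}

\begin{pro}\label{formal}
For $\Omega$ as in Lemma \ref{disp} there is a formal series $T$ of order $l$, without constant term and with $T_1=\Omega$, such that $[K,T]=[S,T]=0$.
\end{pro}
\begin{proof}
We determine $T_k$ recursively from the equation $R_k[T]=G_\Omega Y_k$. Suppose that $T_1,\dots,T_{k-1}$ are polynomials of degree at most $l$ in each variable, and let $T^{<k}$ be the differential polynomial with these symbols. We must put
\begin{equation}\label{Tk}
T_k=G_\Omega Y_k-R_k[T^{<k}].
\end{equation}
By \eqref{br},
\begin{equation}\label{GT}
G_\omega T_k=-[K,T^{<k}]_k ,
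\end{equation}
and the right-hand side is a polynomial. To see that $T_k$ is a polynomial, it is therefore enough to check that \eqref{Tk} is regular along each component of $G_\omega=0$.

For $k=2$ we have $T_2=G_\Omega Y_2$, which is a polynomial because $f$ divides $G_\Omega$. For $k\ge3$, Corollary \ref{loc} covers every component, except for the planes $\xi_i+\xi_j=0$ when $k=3$ and both $\omega$ and $m$ are odd.

In that remaining case $\xi_1+\xi_2$ divides $Q$, so $\Omega$ is odd and $G_\Omega$ vanishes on the planes. Thus $G_\Omega Y_3$ is regular along them by Lemma \ref{alt}. The only term of $R_3[T^{<3}]$ which could have a pole along $\xi_1+\xi_2=0$ is $T_2(\xi_1+\xi_2,\xi_3)Y_2(\xi_1,\xi_2)$. To treat it, note that
\begin{equation}\label{T20}
K_2(0,\xi)=0\quad\Longrightarrow\quad T_2(0,\xi)=0 .
\end{equation}
Indeed, $\xi_1$ is at most a simple factor of $G_\omega(\xi_1,\xi_2)$, so the hypothesis makes $Y_2$ regular along $\xi_1=0$, where $G_\Omega$ vanishes. By Lemma \ref{alt} and \eqref{T20}, a pole of $Y_2$ along $\xi_1+\xi_2=0$, which is simple, is cancelled by $T_2(\xi_1+\xi_2,\xi_3)$. So $T_3$ is a polynomial.

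The terms containing $u_{n+l}$ cancel in $[K,T^{<k}]$, so this function has order at most $n+l-1$. Since $G_\omega$ has degree $n-1$ in $\xi_1$, equation \eqref{GT} shows that $T_k$ has degree at most $l$ in $\xi_1$. This completes the recursion, and $[K,T]=0$ by Lemma \ref{crit}.

By the Jacobi identity, $[S,T]$ is a symmetry of $K$. Its constant term is $s(0)\Omega(0)=0$, and its linear part has symbol $s(0)T_2(0,\xi)$. This vanishes in case (A), and also in case (B) by \eqref{K20} and \eqref{T20}. Hence $[S,T]=0$ by Lemma \ref{crit}.
\end{proof}

\begin{pro}\label{conv}
Every formal series $T\in\C[[u,u_1,\dots,u_l]]$ with $[K,T]=0$ converges near the origin.
\end{pro}
\begin{proof}
Substitute $u_j=\sum_{i=0}^l(i+1)^jy_i$ for all $j\ge0$. The map from $(y_0,\dots,y_l)$ to $(u_0,\dots,u_l)$ is an invertible linear map, so it suffices to prove convergence in the variables $y_i$. Under this substitution $D$ becomes
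\[
\mathcal E=\sum_{i=0}^l(i+1)\,y_i\frac{\p}{\p y_i}.
\]
After division by the separant, the equation $K_*T=T_*K$ takes the form
\begin{equation}\label{fuchs}
\mathcal E^nT=\sum_{j<n}b_j\,\mathcal E^jT+\sum_{i=0}^lv_i\frac{\p T}{\p y_i}.
\end{equation}
Here $b_j$ and $v_i$ are holomorphic, and $v_i(0)=0$ because $K(0)=0$.

Let $t_k$ be the sum of the absolute values of the coefficients of $T$ in degree $k$. The operator $\mathcal E$ multiplies each monomial of degree $k$ by an integer between $k$ and $(l+1)k$. Since $n\ge2$, Cauchy's estimates for $b_j,v_i$ and \eqref{fuchs} give constants $M,r>0$ with
\[
k^nt_k\le Mk^{n-1}\sum_{i=0}^kr^i\,t_{k-i},\qquad k\ge1 .
\]
For $k\ge2M$ it follows that $t_k\le\sum_{i=1}^kr^it_{k-i}$. By induction, $t_k=O\bigl((2r)^k\bigr)$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Take a higher symmetry of \eqref{eq} and normalize the resulting pair as in Sect.\,2. Lemma \ref{disp} and Propositions \ref{formal} and \ref{conv} give functions $T^{(l)}\in\A$ of order $l$, for all $l\in\Sigma$. They commute with both members of the normalized pair, and hence with the right-hand side of \eqref{eq}. The bracket of two of them is a symmetry of the normalized $K$ without constant and linear terms, so it vanishes. By Proposition \ref{list}, the set $\Sigma$ contains both orders of the pair.

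The set $\Sigma$ may depend on the chosen higher symmetry. The three possible sets are nested, so we can make the choice for which $\Sigma$ is largest. Then $\Sigma$ contains the order $l$ of every symmetry of \eqref{eq} with $l\ge2$. By Lemma \ref{sep}, subtracting a constant multiple of $T^{(l)}$ from such a symmetry lowers its order. Repeating this, we reach a symmetry of order at most one.
\end{proof}

For a polynomial equation the functions $T^{(l)}$ need not be polynomials, but the following holds.

\begin{cor}\label{poly}
Let $K=u_n+g(u,\dots,u_{n-1})$, where $n\ge2$ and $g$ is an arbitrary polynomial. If \eqref{eq} has a higher symmetry in $\A$, then it has infinitely many linearly independent polynomial symmetries.
\end{cor}
\begin{proof}
Let $T\in\A$ be a symmetry. We first show that $\p T/\p u_j$ is a polynomial for $j\ge1$, by descending induction on $j$. The operator $\p_T(K_*)$ has order at most $n-1$. So the coefficient of $D^{n+j-1}$ in \eqref{lin} expresses $nD(\p T/\p u_j)$ polynomially through the $u_i$, the functions $\p T/\p u_i$ with $i>j$, and their derivatives. It remains to note that a function $h\in\A$ is a polynomial if $Dh$ is. This follows by descending induction on $i$ from $\p h/\p u_i=\p(Dh)/\p u_{i+1}-D(\p h/\p u_{i+1})$.

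Thus $T$ is the sum of a polynomial and the function $\phi(u)=T(u,0,0,\dots)$, and $[K,\phi]$ is a polynomial. Take the coefficient of $D^{n-1}$ in $[K,\phi]_*$, differentiate it in $u_1$, and set $u_1=u_2=\dots=0$. We find that
\[
L\phi=n\phi''+p_1(u)\phi'+p_0(u)\phi
\]
is a polynomial, where the polynomials $p_0,p_1$ depend only on $K$.

The operator $L$ has a two-dimensional kernel. Its image in $\C[u]$ has finite codimension, because $\deg L(u^i)-i$ is constant for large $i$. Hence the functions $\phi$ with $L\phi\in\C[u]$ form a finite-dimensional space modulo polynomials. So the polynomial symmetries have finite codimension in the space of all symmetries, which is infinite-dimensional by the Main Theorem.
\end{proof}

\section{Conclusion}
We have shown that one higher symmetry of a regular scalar evolution equation forces a commutative hierarchy, whose orders follow the pattern of the Burgers, the KdV or the Sawada--Kotera hierarchy. Modulo symmetries of order at most one, the classification of regular integrable equations is thereby reduced to the orders $2$, $3$ and $5$.

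The constant state is essential to our argument, since it makes the linearized flows constant coefficient operators. Equations that are singular on all constants, such as the generic Krichever--Novikov equation, are not covered, and for this class the two conjectures remain open. A natural next step is to expand around a travelling wave, where the variable $\xi$ would be replaced by a point of a spectral curve. One may also ask whether a relation like \eqref{clos} determines the dispersion laws of integrable differential-difference equations.

\end{document}
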